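\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{de}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\X}{\mathsf X}
\newcommand{\rf}{\rho_{\mathrm f}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dist}{\operatorname{dist}}

\title{On the spectra attainable by one-dimensional Schr\"odinger operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper settles the existence question of one-dimensional inverse spectral theory in the case where no norming constants are supplied: which sequences are the spectrum of a Schr\"odinger operator? It is shown that an increasing unbounded sequence occurs, on the half-line or on the line, if and only if $\lambda_{n+1}-\lambda_n=o(\sqrt{\lambda_n})$. More generally, all Schr\"odinger operators on the half-line, and all semibounded ones on the line, are characterised up to unitary equivalence. The potential can be taken smooth on the line and real analytic on the half-line, where it also obeys a growth bound with optimal exponent. In particular, the primes form such a spectrum exactly when $p_{n+1}-p_n=o(\sqrt{p_n})$, and the ordinates of the zeros of the zeta function form one unconditionally.
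\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and Statement of Main Results}

Inverse spectral theory usually starts from a spectrum together with a set of norming constants. Often only the spectrum is given, and the first question is whether any potential produces it. We answer this question for the equation
\begin{equation}\label{eq:schr}
-\psi''+V(x)\psi=\lambda\psi,
\end{equation}
posed either on $[0,\infty)$ with $\psi(0)=0$, or on $\R$. The potential is always real and locally integrable, and the infinite endpoints are in the limit point case. (The latter is automatic when the operator is bounded below \cite{Hartman}.) We write $H_V$ for the resulting self-adjoint operator. For discrete spectra the result reads as follows.

\begin{theorem}\label{thm:main1}
A sequence $\lambda_1<\lambda_2<\cdots$ tending to $+\infty$ is the spectrum of some $H_V$, on the half-line or on the line, if and only if
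\begin{equation}\label{eq:gapseq}
\lambda_{n+1}-\lambda_n=o\big(\sqrt{\lambda_n}\big).
\end{equation}
When \eqref{eq:gapseq} holds:
\begin{enumerate}[(i)]
\item the sequence is attained on the half-line by a real analytic potential;
\item if $\lambda_{n+1}-\lambda_n=O(\lambda_n^\beta)$ with $\beta<\frac12$, this potential can be chosen with
$|V(x)|\le C(1+x)^{2/(1-2\beta)}$, and for no $\beta$ can the exponent be lowered;
\item the sequence is attained on the line by a potential in $C^\infty(\R)$.
\end{enumerate}
\end{theorem}

Theorem \ref{thm:main2} below extends this statement to arbitrary spectral types.

\begin{remark}
No asymptotic law and no separation of the $\lambda_n$ is assumed. For instance, every such sequence with bounded gaps is the spectrum of a half-line operator with $|V(x)|\le C(1+x^2)$.
\end{remark}

\begin{remark}[Scope]
We do not claim that the potentials tend to $+\infty$. In general they cannot even be bounded below, see Proposition \ref{prop:below}. On the line we treat only semibounded operators, and we give no growth bound.
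\end{remark}

\subsection{The classical inverse problem}\label{sec:classical}
Gel'fand and Levitan \cite{GL} characterised the spectral \emph{measures} of half-line operators by the local regularity of a Fourier transform; see also \cite{Levitan,Marchenko,Remling02,Simon}, and \cite{KS} for square integrable potentials. It follows from their work that the spectrum can be prescribed freely on any bounded interval, a fact exploited by Aronszajn \cite{Aronszajn}. At high energy it cannot. Bounds on spectral gaps go back to Hartman and Putnam \cite{HP}, and the necessity of \eqref{eq:gapseq} is implicit in the asymptotics of the spectral function \cite{Marchenko,Remling03}. The Gel'fand--Levitan criterion does not say which sets carry a measure that satisfies it.

Existence theorems for an infinite discrete spectrum have been obtained by perturbing a model operator, notably the harmonic oscillator \cite{MT,Levitan88,CKK}. Gesztesy and Simon \cite{GS} showed that the half-line potentials with a given discrete spectrum form a connected set, assuming that there is one. They also pointed out the lack of a usable description of spectral measures on the line. For $\delta$-interactions on a bounded interval, Behrndt and Khrabustovskyi \cite{BK} prescribed the essential spectrum and a bounded part of the discrete spectrum. Descriptions up to unitary equivalence exist for Jacobi matrices \cite{Stone} and for Hankel operators \cite{MPT}. To our knowledge none was available for Schr\"odinger operators, even for discrete spectrum.

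Our approach starts from an idea used by Ben-Artzi, Marletta and R\"osler \cite{BMR} for the inverse problem on a finite interval. They replace the spectral data above a cut-off by the free data and solve the Gel'fand--Levitan equation for what remains. A bound on the inverse of the Gel'fand--Levitan operator then converts the size of the discarded data into an error bound for the potential. Here the norming constants are ours to choose. We take them to be the weights of positive quadrature rules, one for each dyadic block of frequencies. The discarded data then become exponentially small on any fixed interval, and the scheme of \cite{BMR} gives both the existence of the potential and its size. On the line we use a single quadrature rule, exact on a space of rational functions.

We now fix notation and state the classical results that will be used. We write $z=k^2$ with $\im k\ge0$, and
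\[
s(x,z)=\frac{\sin kx}{k},\qquad \tilde f(z)=\int_0^\infty f(x)s(x,z)\,dx .
\]
The free spectral measure is $d\rf=\pi^{-1}\sqrt\lambda\,d\lambda$ on $[0,\infty)$. Multiplication by $\lambda$ in $L^2(\R,\mu)$ is denoted by $\X_\mu$. Its unitary equivalence class depends only on the null sets of $\mu$. The letter $C$ denotes constants which may change from line to line.

\begin{de}\label{def:adm}
A positive measure $\rho$ on $\R$ is \emph{admissible} if there is a real even function $h\in C^\infty(\R)$ such that, with $F(x,y)=h(x-y)-h(x+y)$,
\begin{equation}\label{eq:adm}
\int|\tilde f|^2\,d\rho=\|f\|_2^2+\iint F(x,y)f(x)\overline{f(y)}\,dx\,dy,\qquad f\in C_c^\infty(0,\infty).
\end{equation}
\end{de}

By density \eqref{eq:adm} holds for all compactly supported $f\in L^2$, so $I+F\ge0$ on $L^2(0,x)$ for every $x$. In fact $I+F$ is invertible there. If $f\ne0$ were a null vector, then $\tilde f$ would vanish $\rho$-a.e. The functions $\cos(kt)\tilde f$, $0\le t\le 1$, would then be the transforms of infinitely many independent null vectors in $L^2(0,x+1)$, which is impossible because $F$ is compact.

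\begin{theorem}[Gel'fand--Levitan; see {\cite[Ch.~2]{Levitan}}, \cite{Remling02}]\label{thm:GL}
Let $\rho$ be admissible. The equation
\begin{equation}\label{eq:GL}
K(x,y)+F(x,y)+\int_0^xK(x,t)F(t,y)\,dt=0,\qquad 0\le y\le x,
\end{equation}
has a unique solution, and $V(x)=2\frac{d}{dx}K(x,x)$ belongs to $C^\infty[0,\infty)$. The function $\phi(x,z)=s(x,z)+\int_0^xK(x,y)s(y,z)\,dy$ solves \eqref{eq:schr} with $\phi(0)=0$, $\phi'(0)=1$, and
\begin{equation}\label{eq:parseval}
\int\Big|\int g(x)\phi(x,\lambda)\,dx\Big|^2d\rho(\lambda)=\|g\|_2^2
\end{equation}
for compactly supported $g\in L^2$. If $V$ is in the limit point case, in particular if the support of $\rho$ is bounded below, then $\rho$ is the spectral measure of $H_V$, and $H_V\cong\X_\rho$.
\end{theorem}

Let $G(x)$ be the operator on $L^2(0,1)$ with kernel $xF(xu,xv)$. It is unitarily equivalent to $F$ on $L^2(0,x)$. With $b(x)=F(x,x\,\cdot)\in L^2(0,1)$, equation \eqref{eq:GL} gives
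\begin{equation}\label{eq:Kxx}
K(x,x)=-F(x,x)+x\int_0^1 b(x)\,\big(I+G(x)\big)^{-1}b(x)\,du .
\end{equation}

The Weyl function $m$ of a half-line operator is the logarithmic derivative at $0$ of the square integrable solution. It is a Herglotz function with measure $\rho$. In the semibounded case $m(-y^2)=-y+o(1)$ as $y\to+\infty$ (cf.\ \cite[\S4]{Simon}), so that $\rho$ determines $m$.

For a potential on the line let $m_\pm$ be the Weyl functions of $V(\pm x)$, $x\ge0$. Let $\Omega_1,\Omega_2$ be the measures of the Herglotz functions
\[
W_1=\frac{-1}{m_++m_-},\qquad W_2=\frac{m_+m_-}{m_++m_-}.
\]
Kac's multiplicity theorem \cite{Kac,Gilbert} states that
\begin{equation}\label{eq:kac}
H_V\cong\X_{\Omega_1+\Omega_2}\oplus\X_{1_{S}\,d\lambda},\qquad
S=\{\lambda:\ 0<\im m_\pm(\lambda+i0)<\infty\text{ for both signs}\}.
\end{equation}

\subsection{Reformulation and extension of Theorem \ref{thm:main1}}
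Let $A$ be a self-adjoint operator in a separable Hilbert space, with spectrum $\Sigma$. Put $\Sigma^{1/2}=\{k\ge0:k^2\in\Sigma\}$ and
\[
\delta(k)=\sup_{t\ge k}\dist\big(t,\Sigma^{1/2}\big),\qquad k\ge0 .
\]

\begin{de}
We say that $A$ has \emph{small gaps} if $\delta(k)\to0$ as $k\to\infty$. A \emph{gauge} for $A$ is a nondecreasing unbounded function $\kappa:[0,\infty)\to[1,\infty)$ such that $\delta(\kappa(x))\le1/x$ for all large $x$.
\end{de}

Clearly $A$ has a gauge if and only if it has small gaps.

\begin{theorem}\label{thm:main2}
Let $A$ be as above.
\begin{enumerate}[(i)]
\item $A$ is unitarily equivalent to some $H_V$ on the half-line if and only if it has simple spectrum and small gaps. In that case $V$ can be chosen real analytic on $[0,\infty)$.
\item If moreover $A$ is bounded below and $\kappa$ is a gauge for $A$, then the analytic potential in (i) can be chosen so that $|V(x)|\le C\kappa(Cx)^2$ for all $x\ge0$.
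\item Let $A$ be bounded below. Then $A$ is unitarily equivalent to some $H_V$ on the line if and only if it has small gaps, its multiplicity is at most two, and its singular part has multiplicity at most one. In that case $V$ can be chosen in $C^\infty(\R)$.
\end{enumerate}
\end{theorem}

The necessity statements are classical, and so short that we dispose of them here. Half-line operators have simple spectrum, and on the line the restrictions on the multiplicity follow from \eqref{eq:kac}. The next lemma gives the small gaps.

\begin{lemma}\label{lem:nec}
There is an absolute constant $C$ such that, for $A=H_V$ on the half-line or the line and for all $L\ge1$,
\[
\delta(k)\le C/L\qquad\text{whenever}\quad k\ge C+3\int_0^L|V|.
\]
\end{lemma}

\begin{proof}
Let $u$ solve \eqref{eq:schr} with $\lambda=k^2$, $u(0)=1$, $u'(0)=ik$. By Gronwall's inequality $\frac12\le|u|\le\frac32$ and $|u'|\le\frac32k$ on $[0,L]$. Fix a nonzero $\zeta\in C_c^\infty(0,1)$ and set $f=\zeta(\cdot/L)u$. Then $f$ is in the domain of $H_V$ and $\|(H_V-k^2)f\|\le CkL^{-1}\|f\|$. Hence $\dist(k^2,\Sigma)\le Ck/L$, which gives the claim.
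\end{proof}

\begin{proof}[Proof that Theorem \ref{thm:main2} implies Theorem \ref{thm:main1}]
Let $A$ be diagonal with simple eigenvalues $\lambda_n$. It has small gaps exactly when \eqref{eq:gapseq} holds. If $\lambda_{n+1}-\lambda_n=O(\lambda_n^\beta)$, then $\delta(k)=O(k^{2\beta-1})$, and $C(1+x)^{1/(1-2\beta)}$ is a gauge.

It remains to check the optimality of $p=2/(1-2\beta)$. Take $\lambda_n=n^{1/(1-\beta)}$, whose counting function satisfies $N(\lambda)\le\lambda^{1-\beta}$. Suppose $V(x)\le\varepsilon x^p$ for large $x$. Dirichlet bracketing on $[L/2,L]$, with $\varepsilon L^p=\lambda/2$, gives $N(\lambda)\ge c\,\varepsilon^{-1/p}\lambda^{1/2+1/p}-1$ for large $\lambda$, where $c>0$ depends only on $p$. Since $\frac12+\frac1p=1-\beta$, this is impossible for small $\varepsilon$.
\end{proof}

The three sufficiency statements of Theorem \ref{thm:main2} are proved in the next three sections.

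\section{Proof of Theorem \ref{thm:main2}(i): the half-line}\label{sec:half}

\subsection{Preliminary facts regarding positive quadrature}
Let $(I_i)_{i\in\mathbb Z}$ be a locally finite partition of $\R$ into bounded intervals, and let $\nu_i$ be a probability measure on $I_i$. We look for quadrature rules of the form
\begin{equation}\label{eq:sigma}
\sigma=\sum_i c_i|I_i|\,\nu_i,\qquad \tfrac12\le c_i\le\tfrac32 .
\end{equation}
The passage from a Bernstein inequality to a positive rule by duality is a known device, cf.\ \cite{MNW}.

\begin{lemma}\label{lem:quad}
Let $X$ be a linear space of real functions in $C^1(\R)\cap L^1(\R)$ such that
\begin{equation}\label{eq:bern}
\sum_i|I_i|\int_{I_i}|f'|\le\tfrac13\|f\|_1,\qquad f\in X.
\end{equation}
Then there is a measure \eqref{eq:sigma} with $\int f\,d\sigma=\int f\,dt$ for all $f\in X$.
\end{lemma}

\begin{proof}
Put $(Uf)_i=|I_i|\int f\,d\nu_i$. On $I_i$ we have $|f-\int f\,d\nu_i|\le\int_{I_i}|f'|$. By \eqref{eq:bern} it follows that $\frac23\|f\|_1\le\|Uf\|_{\ell^1}\le\frac43\|f\|_1$ and
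\[
\Big|\int f\,dt-\sum_i(Uf)_i\Big|\le\tfrac13\|f\|_1\le\tfrac12\|Uf\|_{\ell^1}.
\]
By the Hahn--Banach theorem there are real numbers $u_i$ with $|u_i|\le\frac12$ such that $\int f\,dt-\sum_i(Uf)_i=\sum_iu_i(Uf)_i$ on $X$. Take $c_i=1+u_i$.
\end{proof}

Fix a real Schwartz function $P$ with $\int P=1$ whose Fourier transform is supported in $[-1,1]$. Put $C_1=\max\{1,\int|tP(t)|\,dt\}$.

\begin{lemma}\label{lem:jackson}
Suppose that all $I_i$ have length $1/(3R)$. Then there is a measure \eqref{eq:sigma} such that, for every $n\ge0$ and $g\in W^{n+1,1}(\R)$,
\[
\Big|\int g\,d\sigma-\int g\,dt\Big|\le3\max_{l\in\{n,n+1\}}(C_1/R)^l\,\|g^{(l)}\|_1 .
\]
\end{lemma}

\begin{proof}
Let $X$ consist of the real $L^1$ functions with Fourier transform supported in $[-R,R]$. Bernstein's inequality $\|f'\|_1\le R\|f\|_1$ gives \eqref{eq:bern}. Take $\sigma$ from Lemma \ref{lem:quad} and write $\mathcal E(g)=\int g\,d\sigma-\int g\,dt$. From \eqref{eq:sigma},
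\[
|\mathcal E(g)|\le\tfrac52\|g\|_1+\tfrac1{2R}\|g'\|_1 .
\]
Let $Tg=g-RP(R\,\cdot)*g$. This operator commutes with differentiation, and $\|Tg\|_1\le C_1R^{-1}\|g'\|_1$. The real and imaginary parts of $g-T^ng$ lie in $X$. Hence $\mathcal E(g)=\mathcal E(T^ng)$, and the estimate follows.
\end{proof}

\subsection{Application to the inverse problem}\label{sec:constr}
Let $A=\X_\mu$ with $\mu$ finite, and let $\kappa$ be a gauge. Denote by $\mu^\sharp$ the image of $\mu|_{[0,\infty)}$ under $\lambda\mapsto\sqrt\lambda$. For large $j$ put
\begin{equation}\label{eq:scales}
x_j=\sup\{x:\kappa(x)\le2^j\},\qquad R_j=\frac{x_j}{7},\qquad r_{j+1}=\frac{R_j}{3eC_1}.
\end{equation}
These sequences are finite, nondecreasing and unbounded. Fix $j_0\ge1$ so large that $r_{j_0}\ge4$ and $\delta(2^j)\le1/x_j$ for all $j\ge j_0$. If $A$ is bounded below, we also require $\Sigma\subset[-4^{j_0},\infty)$.

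For $j\ge j_0$, partition $\R$ into intervals $[t,t+1/(3R_j))$, one of which begins at $2^j$. Their length exceeds $2\delta(2^j)$. So each interval contained in $[2^j,\infty)$ has a point of $\Sigma^{1/2}$ in its interior, and therefore has positive $\mu^\sharp$-measure. On these intervals let $\nu_i$ be the normalised restriction of $\mu^\sharp$. On the others take normalised Lebesgue measure. Let $\sigma_j$ be the measure given by Lemma \ref{lem:jackson} with $R=R_j$. It is equivalent to $\mu^\sharp$ on $[2^j,\infty)$.

We glue these rules together with cut-off functions of Ehrenpreis type \cite[Ch.~I]{Hormander}. Let $n_j=\lfloor2^jr_j\rfloor$, and let $\eta_j$ be the convolution of $1_{[2^j,\infty)}$ with $n_j$ copies of $r_j1_{[0,1/r_j]}$. Then $\eta_j$ is nondecreasing, vanishes exactly on $(-\infty,2^j]$, equals $1$ on $[2^{j+1},\infty)$, and satisfies
\begin{equation}\label{eq:eta}
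\|\eta_j^{(l)}\|_\infty\le(2r_j)^l,\qquad 0\le l\le n_j .
\end{equation}
The function $\chi_j=\eta_j-\eta_{j+1}$ is nonnegative and supported in $[2^j,2^{j+2}]$. Define $\tau_j$ by
\[
\int g\,d\tau_j=\frac2\pi\int g(k^2)\,k^2\chi_j(k)\,d\sigma_j(k).
\]
With Lebesgue measure in place of $\sigma_j$ this would be $\chi_j(\sqrt\lambda)\rf$. By \eqref{eq:sigma}, $\tau_j(\R)\le C8^j$. Finally, with $\rho_*=e^{-\lambda^2}\mu|_{(-\infty,4^{j_0}]}$, put
\begin{equation}\label{eq:rho}
\rho=\rho_*+\sum_{j\ge j_0}\tau_j,\qquad
\rho_J=\rho_*+\sum_{j_0\le j<J}\tau_j+\eta_J(\sqrt\lambda)\,\rf\quad(J\ge j_0).
\end{equation}
Since $\sum_j\chi_j=\eta_{j_0}$ is positive on $(2^{j_0},\infty)$, the measure $\rho$ is equivalent to $\mu$. The measure $\rho_J$ is its truncation: it equals $\rf$ on $(4^{J+1},\infty)$. Because
\[
s(x,\lambda)s(y,\lambda)=\frac{\cos k(x-y)-\cos k(x+y)}{2\lambda},
\]
each $\rho_J$ is admissible, with the entire function
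\[
h_J(t)=\int\frac{\cos(t\sqrt\lambda)-1}{2\lambda}\,d(\rho_J-\rf)(\lambda).
\]

\begin{lemma}\label{lem:h}
The functions $h_J$ converge locally uniformly to an entire function $h$, and
\begin{equation}\label{eq:htail}
|h(t)-h_J(t)|\le Ce^{-2^{J-2}r_J}\qquad\text{for }t\in\C,\ |t|\le r_J/8 .
\end{equation}
\end{lemma}

\begin{proof}
We have
\[
h_{j+1}(t)-h_j(t)=\frac1\pi\int\chi_j(k)(\cos kt-1)\,\big(d\sigma_j(k)-dk\big).
\]
Let $|t|\le r_j/8$ and $g(k)=\chi_j(k)e^{ikt}$. On the support of $\chi_j$ we have $|e^{ikt}|\le e^{2^{j-1}r_j}$. By \eqref{eq:eta} and the Leibniz rule,
\[
\|g^{(l)}\|_1\le6\cdot2^j\,e^{2^{j-1}r_j}(3r_{j+1})^l,\qquad l\le n_j .
\]
Apply Lemma \ref{lem:jackson} with $n=n_j-1$. Since $3r_{j+1}C_1/R_j=1/e$, we obtain
\[
\Big|\int g\,d\sigma_j-\int g\,dk\Big|\le C2^je^{2^{j-1}r_j-n_j}\le C2^je^{-2^{j-1}r_j}.
\]
Using this at $t$, $-t$ and $0$, and recalling that $r_j\ge4$, we find
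\[
|h_{j+1}(t)-h_j(t)|\le C2^je^{-2^j}e^{-2^{j-2}r_j}.
\]
Summation over $j\ge J$ completes the proof.
\end{proof}

For $f\in C_c^\infty(0,\infty)$ the function $\tilde f(\lambda)$ decays rapidly as $\lambda\to+\infty$. We may therefore let $J\to\infty$ in \eqref{eq:adm}, and conclude that $\rho$ is admissible with the function $h$. Let $V$ be the potential given by Theorem \ref{thm:GL}. The maps $G$ and $b$ in \eqref{eq:Kxx} are entire, and $I+G(x)$ is invertible for $x\ge0$. Hence $V$ is real analytic on $[0,\infty)$.

It remains to verify the limit point case when $\Sigma$ is not bounded below. Suppose that it fails, so that $\phi(\cdot,i)\in L^2(0,\infty)$. For a compactly supported $f\in L^2$ we can write $\tilde f(z)=\int g\,\phi(\cdot,z)$, where the compactly supported function $g$ solves the Volterra equation $(I+K^*)g=f$. By \eqref{eq:parseval},
\begin{equation}\label{eq:lc}
|\tilde f(i)|\le\|\phi(\cdot,i)\|_2\,\|\tilde f\|_{L^2(\rho)} .
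\end{equation}
For $\re w>0$ the function $f(x)=xe^{-x^2/(4w)}$ has transform $2\sqrt\pi\,w^{3/2}e^{-w\lambda}$. Cut $f$ off smoothly at $x\approx n$ and let $n\to\infty$. The transforms converge pointwise in $\C$. They also converge in $L^2(\rho)$: on $[0,\infty)$ they decay rapidly, uniformly in $n$, and on $(-\infty,0)$ they are bounded by $Ce^{C|\lambda|}$, while $\rho=e^{-\lambda^2}\mu$ there. So \eqref{eq:lc} holds for $f$. With $w=1+it$ it reads
\[
e^t\le\|\phi(\cdot,i)\|_2\,\|e^{-\lambda}\|_{L^2(\rho)}<\infty\qquad\text{for all }t\in\R,
\]
which is absurd. Thus $H_V\cong\X_\rho\cong A$. \qed

\section{Proof of Theorem \ref{thm:main2}(ii): the size of the potential}

We keep the notation of Section \ref{sec:constr} and assume that $A$ is bounded below. Let $V_J$ be the potential belonging to $\rho_J$, and put $a_J=2^{J+1}$. We first bound $V_J$ on the whole half-line. We then show that $V_J$ is close to $V$ on an interval of length comparable to $r_J$.

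\subsection{Truncated spectral data}
The following is a half-line version of Lundina's bound for reflectionless potentials \cite{Lundina}; see also \cite{HMR}.

\begin{lemma}\label{lem:lundina}
Let $a,D>0$. Let $\varrho$ be a positive measure on $[-a^2,\infty)$ which equals $\rf$ on $(a^2,\infty)$ and satisfies $\varrho([-a^2,a^2])\le Da^3$. Then its potential $q$ satisfies
\[
|q(x)|\le 72(D+1)^{2/3}a^2,\qquad x\ge0 .
\]
\end{lemma}

\begin{proof}
The measure $\varrho$ is admissible, so $q$ is smooth. Its Weyl function is $m=ik+g$ with $g(z)=\int(\lambda-z)^{-1}d(\varrho-\rf)$. The function $g$ is holomorphic outside $[-a^2,a^2]$ and real on the real axis. Put $\hat a=3(D+1)^{1/3}a$. For $\im z>0$ and $|z|>\hat a^2$,
\begin{equation}\label{eq:img}
|\im g(z)|\le\frac{4(D+1)a^3}{|z|^2}\im z<\frac{\im z}{2|k|}\le\im(ik).
\end{equation}
Let $\psi_\pm$ be the solutions with $\psi_\pm(0)=1$ and $\psi_\pm'(0)=g\pm ik$. Then $\psi_+$ is square integrable for $z$ off the spectrum. The product $p(x,z)=\psi_+\psi_-$ is even in $k$. It is therefore holomorphic in $|z|>\hat a^2$, and it is real for real $z$. We claim that it takes no value in $(-\infty,0]$ there.

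If $\im z>0$, then by \eqref{eq:img}
\begin{align*}
\im(\psi_+'\overline{\psi_+})(x)&=\im z\int_x^\infty|\psi_+|^2>0,\\
-\im(\psi_-'\overline{\psi_-})(x)&=\im(ik-g)+\im z\int_0^x|\psi_-|^2>0 .
\end{align*}
So $p\neq0$, and $2ik/p=\psi_+'/\psi_+-\psi_-'/\psi_-$ has positive imaginary part. As $\re k>0$, this excludes $p<0$. The lower half-plane follows by symmetry. For $z>\hat a^2$ we have $\psi_-=\overline{\psi_+}$ with nonzero Wronskian, so $p>0$. For $z<-\hat a^2$ we are below the spectrum. Then $\psi_+>0$ and $\phi\ge0$, so that $\psi_-=\psi_++2|k|\phi>0$. The claim is proved.

Thus $\sqrt p$ has positive real part on $|z|>\hat a^2$, and it extends holomorphically to $\infty$. Write $p=p_0(x)+p_1(x)z^{-1}+\cdots$. A product of two solutions with Wronskian $2ik$ satisfies
\[
(p')^2-2pp''+4(q-z)p^2=-4z .
\]
Comparing coefficients gives $p_0=1$ and $p_1=q/2$, that is, $\sqrt p=1+q(x)/(4z)+\cdots$. Carath\'eodory's coefficient inequality now yields $|q(x)|/4\le2\hat a^2$.
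\end{proof}

The measures $\rho_J$ satisfy the hypotheses with $a=a_J$ and with $D$ independent of $J$. Hence
\begin{equation}\label{eq:VJ}
\sup_{x\ge0}|V_J(x)|\le Ca_J^2 .
\end{equation}

\subsection{Error control}
We use the following case of Nazarov's uncertainty inequality \cite{Nazarov}: if $g\in L^2(\R)$ is supported in $[-x,x]$, then
\begin{equation}\label{eq:nazarov}
\|g\|_2^2\le Ce^{Cax}\int_{|k|>a}|\hat g(k)|^2\,dk,
\end{equation}
with an absolute constant $C$.

\begin{prop}\label{prop:error}
There are constants $C$ and $M$, independent of $J$, such that
\[
|V(x)-V_J(x)|\le Ce^{-a_Jr_J/16}\qquad\text{for }1\le x\le r_J/M .
\]
\end{prop}

\begin{proof}
Write $a=a_J$, and let $F_J,G_J,b_J$ be the objects in \eqref{eq:Kxx} belonging to $\rho_J$. Differentiating \eqref{eq:Kxx} expresses $V(x)$ as a sum of finitely many products. Each has at most five factors from the list
\begin{equation}\label{eq:list}
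\tfrac{d}{dx}F(x,x),\qquad b(x),\qquad b'(x),\qquad G'(x),\qquad(I+G(x))^{-1},
\end{equation}
and possibly a factor $x$. The same holds for $V_J(x)$.

The measure $\rho_J-\rf$ is supported in $[-a^2,a^2]$ and has total variation at most $Ca^3$. So $F_J$ and its gradient are bounded by $Ca^3x^2e^{2ax}$ on $[0,x]^2$. Next, for $f\in L^2(0,x)$, apply \eqref{eq:nazarov} to the odd extension of $f$. This gives
\[
\langle(I+F_J)f,f\rangle=\int|\tilde f|^2d\rho_J\ge\frac2\pi\int_a^\infty|k\tilde f(k^2)|^2dk\ge C^{-1}e^{-Cax}\|f\|_2^2 .
\]
Since $a,x\ge1$, there is a constant $C_2\ge1$, independent of $J$ and $x$, such that all the quantities \eqref{eq:list} for $\rho_J$ have norm at most $e^{C_2ax}$.

Now let $x\le r_J/M$ with $M\ge24$. By \eqref{eq:htail} and Cauchy's estimate, $h-h_J$ and its derivative are $O(e^{-ar_J/8})$ on $[-2x,2x]$. After enlarging $C_2$, the first four quantities in \eqref{eq:list}, and also $G(x)$, differ from their counterparts for $\rho_J$ by at most $e^{C_2ax-ar_J/8}$. Take $M=128C_2$. Then $\|G-G_J\|\,\|(I+G_J)^{-1}\|\le\frac12$, and a Neumann series gives
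\[
\|(I+G)^{-1}-(I+G_J)^{-1}\|\le2e^{3C_2ax-ar_J/8}.
\]
Changing one factor at a time, we obtain
\[
|V(x)-V_J(x)|\le Ce^{8C_2ax-ar_J/8}\le Ce^{-ar_J/16}.\qedhere
\]
\end{proof}

We can now finish the proof. For $x\le1$ the bound is trivial. Given $x\ge1$, let $J\ge j_0$ be the least index with $r_J\ge Mx$. By \eqref{eq:VJ} and Proposition \ref{prop:error}, $|V(x)|\le Ca_J^2$. If $J=j_0$ we are done, since $\kappa\ge1$. Otherwise $r_{J-1}<Mx$, and \eqref{eq:scales} gives $x_{J-2}<C'x$ with $C'=21eC_1M$. This means that $\kappa(C'x)>2^{J-2}$, so $a_J<8\kappa(C'x)$. \qed

\section{Proof of Theorem \ref{thm:main2}(iii): the line}

On the line there are two Weyl functions to choose, and the spectrum depends on them nonlinearly. We write $m_\pm=ik\frac{1+\theta_\pm}{1-\theta_\pm}$. The spectral measure class will then depend only on the product $\theta_+\theta_-$. We use quadrature to construct this product so that it has a large square factor $B^2$, and we give one copy of $B$ to each half-line.

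\subsection{Preliminary facts regarding Schur functions}
Let $\mathcal S$ be the set of holomorphic functions $\theta$ on the upper half-plane $\C_+$ with $|\theta|\le1$ and $\theta(-\bar k)=\overline{\theta(k)}$. Let $\Gamma$ be the curve $\{x+i\log(e+|x|):x\in\R\}$. We call $\theta\in\mathcal S$ \emph{flat} if $\theta(k)=O(|k|^{-N})$ on $\Gamma$ for every $N$. By the Phragm\'en--Lindel\"of principle the same bounds then hold above $\Gamma$.

For an even positive measure $\sigma$ with $\int(1+t^2)^{-1}d\sigma<\infty$ put
\begin{equation}\label{eq:Phi}
\Phi_\sigma(k)=\frac1{\pi i}\int\frac{k\,d\sigma(t)}{t^2-k^2},\qquad k\in\C_+ .
\end{equation}
The real part of $\Phi_\sigma$ is the Poisson integral of $\sigma$, and $\Phi_\sigma\equiv1$ for Lebesgue measure. Moreover $ik\Phi_\sigma(k)$ is a Herglotz function of $z=k^2$. Its measure $\rho_\sigma$ is the image of $\pi^{-1}t^2d\sigma(t)$ under $t\mapsto t^2$.

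\begin{lemma}\label{lem:flat}
If $\theta$ is flat, then $ik\frac{1+\theta}{1-\theta}$ is the Weyl function of a nonnegative half-line operator whose potential is smooth and vanishes to infinite order at $0$.
\end{lemma}

\begin{proof}
Since $\theta(iy)\to0$, the Herglotz representation gives $\frac{1+\theta}{1-\theta}=\Phi_\sigma$ for some even $\sigma$. Put $w=\theta/(1-\theta)$. Then $\sigma-dt$ is the boundary value of $w(k)+w(-\bar k)$. Hence, for $u\in C_c^\infty(\R)$,
\[
\int\hat u\,(d\sigma-dt)=\int_{\R+i}\big(\hat u(k)+\hat u(-k)\big)w(k)\,dk .
\]
Between $\R+i$ and $\Gamma$ the function $w$ is polynomially bounded and $\hat u(\pm k)$ decays rapidly. So the contour may be moved to $\Gamma$. It follows that the Fourier transform of $(\sigma-dt)/2\pi$ is
\[
h(t)=\frac1\pi\int_\Gamma w(k)\cos kt\,dk .
\]
On $\Gamma$ we have $|e^{\pm ikt}|\le(e+|k|)^{|t|}$, so $h$ is smooth. Closing the contour upwards shows that all derivatives of $h$ vanish at $0$.

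If $g$ is the odd extension of $f\in C_c^\infty(0,\infty)$, then $\int|\tilde f|^2d\rho_\sigma=\frac1{4\pi}\int|\hat g|^2d\sigma$. Thus $\rho_\sigma$ is admissible with the function $h$. By \eqref{eq:Kxx} its potential vanishes to infinite order at $0$. The Weyl function of this potential and $ik\Phi_\sigma$ have the same measure, and both equal $-y+o(1)$ at $z=-y^2$. So they coincide.
\end{proof}

\begin{lemma}\label{lem:B}
Let $d:\R\to(0,\infty)$ be even, nonincreasing on $[0,\infty)$, and tend to $0$ at infinity. Then there is a flat Blaschke product $B$ such that
\begin{equation}\label{eq:Blow}
|B(x+iy)|^2\ge\tfrac12\qquad\text{for }0\le y\le2d(x).
\end{equation}
\end{lemma}

\begin{proof}
Put $\zeta_n=n^2+in$ and $\ell_n=\lfloor\min\{n,1/d(n^2/2)\}^{1/2}\rfloor$. Then $\ell_n$ is nondecreasing and unbounded, $\ell_n\le\sqrt n$, and $\ell_nd(n^2/2)\to0$. For a large integer $n_0\ge4d(0)$ let
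\[
B(k)=\prod_{n\ge n_0}\left(\frac{(k-\zeta_n)(k+\bar\zeta_n)}{(k-\bar\zeta_n)(k+\zeta_n)}\right)^{n\ell_n}.
\]
The product converges because $\sum\ell_n/n^2<\infty$, and $B\in\mathcal S$. By symmetry it suffices to consider $k=x+iy$ with $x\ge0$. We use the identities
\[
\Big|\frac{k-\zeta_n}{k-\bar\zeta_n}\Big|^2=1-\frac{4yn}{|k-\bar\zeta_n|^2}=\Big(1+\frac{4yn}{|k-\zeta_n|^2}\Big)^{-1}.
\]

Let $k\in\Gamma$ with $x$ large, and take $n=\lfloor\sqrt x\rfloor$. Then $|k-\bar\zeta_n|^2\le13n^2$, so $|B(k)|^2\le e^{-4\ell_ny/13}$. As $y=\log(e+x)$ and $\ell_n\to\infty$, the function $B$ is flat.

Now let $y\le2d(x)$, so that $y\le n_0/2$. Then
\[
-\log|B(k)|\le16y\sum_{n\ge n_0}\frac{n^2\ell_n}{(x-n^2)^2+n^2}.
\]
The terms with $n^2\ge2x$ are at most $4n^{-3/2}$ each. Other terms occur only if $N=\lfloor\sqrt{2x}\rfloor\ge n_0$. Since $|x-n^2|\ge n|\sqrt x-n|$, they contribute at most
\[
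\ell_N\sum_n\frac1{(\sqrt x-n)^2+1}\le C\ell_N .
\]
Using $d(x)\le d(N^2/2)$ we arrive at
\[
-\log|B(k)|\le Cd(0)\,n_0^{-1/2}+C\sup_{N\ge n_0}\ell_Nd(N^2/2).
\]
This gives \eqref{eq:Blow} once $n_0$ is large enough.
\end{proof}

Let $X_B$ be the space of rational functions $f$ which are real and finite on $\R$, are $O(k^{-2})$ at infinity, and are such that $B^2f$ is holomorphic in $\C_+$. The next lemma is a simple instance of the weighted Bernstein inequalities for model spaces, cf.\ \cite{Baranov}.

\begin{lemma}\label{lem:bernB}
There is an absolute constant $C_3$ such that, if $d$ is $\frac12$-Lipschitz and \eqref{eq:Blow} holds, then
\[
\int d(t)|f'(t)|\,dt\le C_3\|f\|_1,\qquad f\in X_B .
\]
\end{lemma}

\begin{proof}
The function $g=B^2f$ belongs to the Hardy space $H^1(\C_+)$. Hence $g^*(x)=\sup_{y>0}|g(x+iy)|$ satisfies $\|g^*\|_1\le C\|g\|_1=C\|f\|_1$. If $|x-t|<d(t)$, then $\frac12d(t)\le d(x)\le\frac32d(t)$. By \eqref{eq:Blow} and the symmetry of $f$, in the disc with centre $t$ and radius $d(t)$ the function $f$ is holomorphic and $|f(x+iy)|\le2g^*(x)$. The area form of Cauchy's estimate gives
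\[
d(t)|f'(t)|\le\frac{C}{d(t)}\int_{|x-t|<d(t)}g^*(x)\,dx\le C\int_{|x-t|<2d(x)}\frac{g^*(x)}{d(x)}\,dx .
\]
Now integrate over $t$.
\end{proof}

\subsection{Application to the inverse problem}
Adding a constant to $A$ preserves the hypotheses, so we may assume $\Sigma\subset[1,\infty)$. By the assumption on the multiplicity,
\[
A\cong\X_\mu\oplus\X_{1_{S_A}d\lambda},
\]
where $\mu$ is a finite measure with support $\Sigma$, and $S_A$ is a Borel set on which $d\mu/d\lambda>0$ almost everywhere. Extend $\mu^\sharp$ to an even measure on $\R$.

Put $t_0=0$ and $t_{i+1}=t_i+3\delta(t_i)+(1+t_i)^{-1}$. The intervals $[t_i,t_{i+1})$ and their mirror images (the origin being counted once) form a partition $(I_i)$ of $\R$. Their lengths decrease to $0$ at infinity, and each has positive $\mu^\sharp$-measure. Let $\nu_i$ be the normalised restriction of $\mu^\sharp$ to $I_i$. Choose a $\frac12$-Lipschitz function $d$ as in Lemma \ref{lem:B} with $d\ge3C_3|I_i|$ on $I_i$, and let $B$ be the corresponding Blaschke product.

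By Lemma \ref{lem:bernB}, the space $X_B$ satisfies \eqref{eq:bern}. Let $\sigma$ be the even part of the measure provided by Lemma \ref{lem:quad}. It is equivalent to $\mu^\sharp$, so $\rho_\sigma$ is equivalent to $\mu$. It agrees with Lebesgue measure on the even functions in the complex span of $X_B$. If $\zeta$ is a zero of $B^2$ of order $n$, these functions include
\[
t\mapsto\frac{\partial^l}{\partial k^l}\,\frac{k}{t^2-k^2}\bigg|_{k=\zeta},\qquad 0\le l<n,
\]
because $-\bar\zeta$ is a zero of the same order. By \eqref{eq:Phi}, $\Phi_\sigma-1$ vanishes at $\zeta$ to order at least $n$. Consequently
\[
\Theta:=\frac{\Phi_\sigma-1}{\Phi_\sigma+1}=B^2\Psi\qquad\text{with }\Psi\in\mathcal S .
\]
Since $\sigma$ vanishes near $0$, we have $\Psi\not\equiv0$, and $\Phi_\sigma(iy)\to0$ as $y\downarrow0$.

Let $\Psi_1\in\mathcal S$ be the outer function with $|\Psi_1(t)|=|\Psi(t)|^{1/2}$ for $t^2\in S_A$ and $|\Psi_1(t)|=1$ otherwise. Then $\Psi/\Psi_1\in\mathcal S$. Define
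\[
\theta_-=B\Psi_1,\qquad\theta_+=B\Psi/\Psi_1,\qquad\Phi_\pm=\frac{1+\theta_\pm}{1-\theta_\pm}.
\]
Both $\theta_\pm$ are flat, since $|\theta_\pm|\le|B|$. By Lemma \ref{lem:flat}, $m_\pm=ik\Phi_\pm$ are the Weyl functions of potentials $V_\pm$ that vanish to infinite order at $0$. Hence $V(\pm x)=V_\pm(x)$, $x\ge0$, defines a potential $V\in C^\infty(\R)$. It remains to identify the two summands in \eqref{eq:kac}.

From $\theta_+\theta_-=\Theta$ we get
\begin{equation}\label{eq:key}
\frac{1+\Phi_+\Phi_-}{\Phi_++\Phi_-}=\Phi_\sigma,\qquad\text{that is,}\qquad zW_1+W_2=ik\Phi_\sigma .
\end{equation}
By Stieltjes inversion, $\lambda\,d\Omega_1+d\Omega_2=d\rho_\sigma$. So $\Omega_1+\Omega_2$ is equivalent to $\mu$ on $(0,\infty)$, and $\Omega_2(\{0\})=0$. On the imaginary axis $\Phi_\pm>0$. Therefore $W_1$ and $W_2$ are holomorphic and real on $(-\infty,0)$, where their measures vanish. Also, by \eqref{eq:key},
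\[
\Omega_1(\{0\})=\lim_{y\downarrow0}\frac{y}{\Phi_+(iy)+\Phi_-(iy)}\le\lim_{y\downarrow0}y\,\Phi_\sigma(iy)=0 .
\]
Thus $\Omega_1+\Omega_2$ is equivalent to $\mu$ on $\R$.

Finally, for almost every $t>0$ we have $\im m_\pm(t^2+i0)>0$ if and only if $|\theta_\pm(t)|<1$. If $t^2\notin S_A$, then $|\theta_-(t)|=1$. For almost every $t$ with $t^2\in S_A$ we have $\re\Phi_\sigma(t)=d\sigma/dt>0$, and so $|\theta_\pm(t)|=|\Theta(t)|^{1/2}<1$. Hence $S=S_A$ up to a Lebesgue null set, and $H_V\cong A$. \qed

\section{Arithmetic Examples}

Potentials with arithmetic spectra have been sought in the physics literature. Wu and Sprung \cite{WS} fitted a potential numerically to the first zeros of the zeta function. Mussardo \cite{Mussardo} derived a semiclassical potential for the primes, and potentials reproducing finitely many primes were realised experimentally in \cite{CMT}. Those constructions are approximate or finite. For the exact infinite problem we have the following answers.

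\begin{corollary}
The primes $p_1<p_2<\cdots$ form the spectrum of a Schr\"odinger operator, on the half-line or on the line, if and only if $p_{n+1}-p_n=o(\sqrt{p_n})$. If $p_{n+1}-p_n=O(\log^2p_n)$, as conjectured by Cram\'er, then they are attained on the half-line by a real analytic potential with $V(x)=O(x^2\log^4x)$.
\end{corollary}

\begin{proof}
The first statement is Theorem \ref{thm:main1}. Under Cram\'er's conjecture $\delta(k)=O(k^{-1}\log^2k)$. So $C(1+x)\log^2(e+x)$ is a gauge, and Theorem \ref{thm:main2}(ii) applies.
\end{proof}

In particular, the existence of such a potential would imply that there is a prime between any two sufficiently large consecutive squares.

\begin{corollary}
Let $0<\gamma_1<\gamma_2<\cdots$ be the distinct positive ordinates of the zeros of the Riemann zeta function. Each of the sequences $(\gamma_n)$ and $(\frac14+\gamma_n^2)$ is the spectrum of an operator on the line with smooth potential, and of an operator on the half-line with real analytic potential. For $(\gamma_n)$ the half-line potential can be chosen to be $O(x^2)$.
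\end{corollary}

\begin{proof}
By Littlewood's theorem $\gamma_{n+1}-\gamma_n\to0$ \cite[\S9.11]{Titchmarsh}. Hence both sequences satisfy \eqref{eq:gapseq}, and Theorem \ref{thm:main1}(ii) applies to the first with $\beta=0$.
\end{proof}

The ordinates are an input to this construction, so it has no bearing on the Riemann hypothesis.

\appendix
\section{Further Implications}

We record two more consequences of the main theorem, and one limit to what it can be expected to give.

\begin{corollary}
A closed set $\Sigma\subset\R$ is the spectrum of a half-line Schr\"odinger operator if and only if $\dist(\lambda,\Sigma)=o(\sqrt\lambda)$ as $\lambda\to+\infty$. If $\Sigma$ is bounded below, the same holds on the line.
\end{corollary}

\begin{proof}
Apply Theorem \ref{thm:main2} to $\X_\mu$, where $\mu$ is any finite measure with support $\Sigma$.
\end{proof}

\begin{corollary}
A sequence $\lambda_1<\lambda_2<\cdots$ tending to $+\infty$ is the spectrum of a half-line operator with polynomially bounded potential if and only if $\lambda_{n+1}-\lambda_n=O(\lambda_n^\beta)$ for some $\beta<\frac12$.
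\end{corollary}

\begin{proof}
Sufficiency is Theorem \ref{thm:main1}(ii). If $|V(x)|\le C(1+x)^p$ with $p\ge0$, then Lemma \ref{lem:nec} gives $\delta(k)=O(k^{-1/(p+1)})$. So we may take $\beta=\frac12-\frac1{2(p+1)}$.
\end{proof}

\begin{prop}\label{prop:below}
There is a sequence $\lambda_1<\lambda_2<\cdots$ tending to $+\infty$, with bounded gaps, which is not the spectrum of any half-line operator whose potential is bounded below.
\end{prop}

\begin{proof}
Ashbaugh and Benguria \cite{AB} proved that the Dirichlet eigenvalues of a nonnegative potential on a bounded interval satisfy $\lambda_{2n}\le4\lambda_n$. Letting the interval exhaust the half-line, we see that $V\ge-c$ implies $\lambda_{2n}+c\le4(\lambda_n+c)$.

Take the positive integers and, for each $j\ge1$, add $10^{j+1}$ points in $(10^j-1,10^j)$. If $\lambda_n=10^j$, then $n>10^{j+1}$, while only $4\cdot10^j$ terms of the sequence lie in $(10^j,5\cdot10^j]$. Hence $\lambda_{2n}>5\lambda_n$ for infinitely many $n$, which contradicts the inequality above.
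\end{proof}

\end{document}
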